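\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\p{\partial}
\def\O{\Omega}
\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\H{{\mathcal H}}
\numberwithin{equation}{section}

\title[Convergence to stationary states]{Convergence to stationary states for semilinear wave equations in exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study semilinear wave equations outside an obstacle in $\R^3$, with inhomogeneous Dirichlet or Neumann data. For the defocusing cubic equation and any nontrapping obstacle, every finite energy solution converges locally in energy to the set of stationary solutions. No symmetry or smallness is assumed, and a compactly supported potential is allowed. The same holds for $3<p<5$ outside a convex obstacle, and for the quintic equation with a potential in the whole space. Outside a nontrapping obstacle, a defocusing quintic wave with homogeneous boundary data scatters unless it concentrates. These results rest on a Liouville theorem which needs no sign condition, and which also applies to systems with mixed boundary conditions.
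\end{abstract}

\maketitle

\section{Introduction}

We study the behavior as $t\to\infty$ of global solutions to
\begin{equation}\label{P}
\Box u+f(x,u)=0\quad\mbox{in }\;(0,\infty)\times D,\qquad D=\R^3\setminus\overline\O .
\end{equation}
Here $\Box=\p_{tt}-\Delta$, the obstacle $\O$ is a smooth bounded open set, possibly empty, and $D$ is connected. The unknown takes values in $\R^k$, and $f(x,y)$, $\p_yf(x,y)$ are continuous on $\overline D\times\R^k$. Each component satisfies either the Dirichlet condition
\begin{equation}\label{BC1}
u_i=g_i\quad\mbox{on }\;(0,\infty)\times\p\O,
\end{equation}
or the Neumann condition
\begin{equation}\label{BC2}
\frac{\p u_i}{\p\nu}=g_i\quad\mbox{on }\;(0,\infty)\times\p\O,
\end{equation}
so that mixed problems are included. The data $g_i\in C^\infty(\p\O)$ do not depend on time and may change sign.

\medskip
Zhang \cite{Zhang} discovered that nonnegative Neumann data produce a new critical power for $\Box u=|x|^a|u|^p$, equal to $3+a$ in dimension three. Jleli, Samet and Ye \cite{JSY} treated Dirichlet, Neumann and mixed conditions for the inequalities associated with the system
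\begin{equation}\label{Sys}
\Box u_1=|x|^a|u_2|^p,\qquad \Box u_2=|x|^b|u_1|^q .
\end{equation}
Their threshold is that of the stationary problem. Their proof averages over times much longer than the spatial scale, and depends on the sign of the nonlinearity. Thus the stationary problem determines the exponents for which global solutions exist. We ask whether it also describes these solutions: \emph{does a global solution converge, on bounded sets, to a stationary one?}

\medskip
For $f=0$ and $g=0$ this is the problem of local energy decay. The decay is uniform for star-shaped obstacles \cite{Mo}, and more generally for \emph{nontrapping} ones, for which every generalized ray leaves any ball in a bounded time \cite{V,MRS,Me,MS}. For large nonlinear waves, the known results need more.
\begin{itemize}
\item For defocusing powers, decay comes from multiplier identities with a boundary term of good sign. This covers star-shaped obstacles with the Dirichlet condition \cite{St,BSS} and some other special geometries \cite{AS,LL}. For the quintic equation, local energy decay and scattering are conjectured for all nontrapping obstacles, see \cite{LL}.
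\item For the Neumann condition the boundary term has no sign. The radial quintic problem outside a ball was solved by Duyckaerts and Lafontaine \cite{DL}.
\item When there are several stationary solutions, attraction to them has been proved for particular models \cite{KK} and under radial symmetry \cite{JLX,DY}. In particular, Jia, Liu and Xu \cite{JLX} treated radial solutions of the defocusing quintic equation with a potential. Nonradial solutions which scatter to a steady state, and their perturbations, are studied in \cite{JLSX}.
\end{itemize}

\medskip
We first specify the notion of solution. Let $\H$ be the space of pairs $(z_0,z_1)$ with $z_0\in L^6(D)$ and $\nabla z_0,z_1\in L^2(D)$, such that the Dirichlet components of $z_0$ vanish on $\p\O$. With the norm $\|(\nabla z_0,z_1)\|_{L^2}$, the linear problem with $g=0$ defines a unitary group $S(t)$ on $\H$. Fix $G\in C_c^\infty(\overline D)$ satisfying the boundary conditions. We write $\p u=(\p_tu,\nabla u)$ and $D_R=D\cap B_R$.

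\begin{defn}
A function $u$ is a solution on an interval $I$ if $(u-G,\p_tu)\in C(I,\H)$, $f(x,u)\in L^1_{loc}(I,L^2(D))$, and $u-G$ satisfies Duhamel's formula with the source $\Delta G-f(x,u)$. It is global if $I=[0,\infty)$ and entire if $I=\R$. The set of time independent solutions is denoted by $\mathcal S$.
\end{defn}

Consider first the scalar defocusing nonlinearity with a potential of arbitrary sign,
\begin{equation}\label{Def}
f(x,u)=|u|^{p-1}u+W(x)u,\qquad 3\le p\le5,\quad W\in C_c^\infty(\R^3).
\end{equation}
If $u(0)\in L^{p+1}(D)$, conservation of energy bounds $\|\p u(t)\|_{L^2}+\|u(t)\|_{L^{p+1}}$. For $p<5$, it is then standard that every such datum gives a global solution. For $p=5$, see \cite{BLP,BP} when $g=0$, $W=0$, and \cite{JLX} when $\O=\emptyset$. Our main theorem reads as follows.

\begin{thm}\label{T1}
Let $f$ be given by \eqref{Def}. Let $u$ be a global solution under \eqref{BC1} or \eqref{BC2}, with $u(0)\in L^{p+1}(D)$. Assume one of the following:
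\begin{itemize}
\item[(i)] $p=3$ and $\O$ is nontrapping;
\item[(ii)] $3<p<5$ and $\O$ is convex;
\item[(iii)] $p=5$ and $\O$ is empty;
\item[(iv)] $p=5$, $\O$ is nontrapping, and $u$ does not concentrate:
\begin{equation}\label{NC}
\lim_{K\to\infty}\;\sup_{t\ge0}\int_{\{|u(t)|>K\}}u(t)^6dx=0 .
\end{equation}
\end{itemize}
Then for every $R>0$,
\begin{equation}\label{Conv}
\lim_{t\to\infty}\;\inf_{U\in\mathcal S}\Big(\|u(t)-U\|_{L^{p+1}(D)}+\|\p(u-U)(t)\|_{L^2(D_R)}\Big)=0 .
\end{equation}
If $W\ge0$, then $\mathcal S$ has exactly one element, which is $0$ when $g=0$.
\end{thm}

The empty set counts as convex and nontrapping. Part (i) gives local energy decay for all finite energy solutions of $\Box u+u^3=0$ outside any nontrapping obstacle, under both boundary conditions. Part (iii) removes radial symmetry from the local convergence in \cite{JLX}, for compactly supported potentials. Part (iv) has the following consequence.

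\begin{cor}\label{C1}
Let $\O$ be nontrapping, and let $u$ be a global solution of $\Box u+u^5=0$ with the homogeneous Dirichlet or Neumann condition. If \eqref{NC} holds, then $u$ scatters, that is, $S(-t)(u,\p_tu)(t)$ converges in $\H$. If $\{(u,\p_tu)(t):t\ge0\}$ is relatively compact in $\H$, then $u=0$.
\end{cor}

\begin{rem}
We do not prove the full quintic conjecture, since \eqref{NC} is assumed. The last assertion of Corollary \ref{C1} is the rigidity statement which a concentration-compactness proof of that conjecture requires.
\end{rem}

For nonlinearities of arbitrary sign and for systems, we use the hypothesis
\begin{equation}\label{Geo}
\begin{split}
&\O\mbox{ is convex; or }\O\mbox{ is nontrapping and }f(x,y)\mbox{ is a polynomial in }y\\
&\mbox{with coefficients in }C^\infty(\overline D).
\end{split}
\end{equation}
Solutions may now blow up. We consider those which keep the decay $1/|x|$ of a Newtonian potential or of an outgoing wave.

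\begin{thm}\label{T2}
Assume \eqref{Geo}. Let $u$ be a global solution with $\sup_t\|\p u(t)\|_{L^2}<\infty$ and $|u(t,x)|\le M/(1+|x|)$. Suppose that $f(x,0)=0$ for large $|x|$, and that
$$\sup_{|y|\le M/|x|}|\p_yf(x,y)|=o(|x|^{-2})\quad\mbox{as }|x|\to\infty .$$
Then $\mathcal S\ne\emptyset$, and $\inf_{U\in\mathcal S}\|(u-U,\p(u-U))(t)\|_{L^2(D_R)}\to0$ for every $R$.
\end{thm}

\begin{rem}
Theorem \ref{T2} applies to \eqref{Sys}, under each of the three types of boundary conditions, when $0\in\O$, $p,q>1$, $p>3+a$ and $q>3+b$. The obstacle may be any convex set, or any nontrapping set if $p,q$ are even integers. For Zhang's equation, $p>3+a$ is the whole supercritical range.
\end{rem}

Both theorems are deduced from a Liouville theorem.

\begin{thm}\label{T3}
Assume \eqref{Geo}. Let $v$ be a bounded entire solution, and define
$$V(t,x)=\sup_{|y|\le|v(t,x)|}|\p_yf(x,y)|.$$
Suppose that
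\begin{equation}\label{H1}
\sup_{t\in\R}\int_{D\setminus B_R}|\p v(t)|^2dx\le C(1+R)^{-1/2}\quad\mbox{for all }R\ge0,
\end{equation}
\begin{equation}\label{H2}
\lim_{R\to\infty}R\,\sup_{t\in\R}\|V(t)\|_{L^3(R<|x|<2R)}=0 .
\end{equation}
Then $v$ is independent of $t$.
\end{thm}

Let us describe the method and its sources. The decay is not extracted from a multiplier at the boundary. We work from infinity towards the obstacle.
\begin{itemize}
\item A weighted energy inequality shows that the limits of $u(t_n+\cdot)$ satisfy \eqref{H1}. It is a variant of the $r^p$ method of Dafermos and Rodnianski \cite{DR} and of Shen's inward and outward energies \cite{Sh}. The boundedness of these limits comes from a double Duhamel argument with Huygens' principle, as in \cite{DoL}.
\item The main new step proves that $\p_tv=0$ far away. We use Carleman estimates with power weights. Their models are Kato's theorem on the Helmholtz equation, see \cite{K} and \cite[\S14.7]{H}, and Regbaoui's estimates for critical potentials \cite{R}. Unique continuation from infinity for waves was developed in \cite{ASS,AlS}, under vanishing conditions which are not available here. We create the vanishing. The estimate for $v(t+h)-v(t)$ is uniform in $h$, and a long time average in $h$ gains one power of $|x|$ for $\p_tv$. This can be repeated indefinitely.
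\item To reach a nonconvex obstacle we show that $v$ is analytic in time. This idea is due to Hale and Raugel \cite{HR}, and was applied to unique continuation by Joly and Laurent \cite{JL}.
\end{itemize}

Section \ref{sec2} contains the preliminary estimates. Theorem \ref{T3} is proved in Section \ref{sec3}, and the other results in Section \ref{sec4}. Section \ref{sec5} lists some remaining questions.

\medskip
We write $x=r\omega$ with $r=|x|$, and $\vec z=(z,\p_tz)$. The norms $L^qL^s$ are taken in $(t,x)$. After a scaling, $\overline\O$ and the supports of $W$ and $f(\cdot,0)$ lie in $B_1$. We fix a smooth nondecreasing function $\chi(r)$, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. Positive constants $C,c$ may depend on the given solution, but not on $t$, $h$, $n$ or the radii, unless this is indicated.

\section{Preliminary estimates}\label{sec2}

\subsection{The linear equation}
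We use two known facts, valid for both homogeneous boundary conditions. By \cite[Theorem 1.1]{BSS} and finite speed of propagation, on an interval $J\ni t_0$ of length at most one,
\begin{equation}\label{Str}
\|z\|_{L^4L^{12}(J\times D)}+\|z\|_{L^{7/2}L^{14}(J\times D)}\le C\big(\|\vec z(t_0)\|_\H+\|\Box z\|_{L^1L^2(J\times D)}\big).
\end{equation}
In $\R^3$ the same bound holds on any interval. Next, if $\O$ is nontrapping, in particular if it is convex, and $\phi\in\H$ is supported in $\overline B_3$, then \cite{V,MRS,Me,MS}
\begin{equation}\label{LED}
\|S(t)\phi\|_{H^1(D_3)\times L^2(D_3)}\le Ce^{-c|t|}\|\phi\|_\H .
\end{equation}

\begin{lem}\label{L1}
Let $\rho,\rho'\ge1$, let $\phi\in\H$ be supported in $\overline B_\rho$, and put $\vec z=S(t)\phi$. Then
$$\|\p z(t)\|_{L^2(D_{\rho'})}\le Ce^{-c(|t|-\rho-\rho')}\|\phi\|_\H .$$
\end{lem}

\begin{proof}
We may assume $t\ge\rho+\rho'+5$. Let $y$ be the free wave in $\R^3$ with data $\chi\phi$. By Huygens' principle, $y=0$ on $B_3$ after the time $\rho+3$. The data and the source of $z-\chi y$ are supported in $\overline B_2$. Hence \eqref{LED} bounds $\vec z(s)$ on $D_3$ by $Ce^{-c(s-\rho)}\|\phi\|_\H$ for $s\ge\rho+3$. Now $\chi z$ solves a wave equation in $\R^3$ with the source $-[\Delta,\chi]z$. By Huygens' principle again, its values on $B_{\rho'}$ at time $t$ depend only on this source at times $s\ge t-\rho'-2$. The energy inequality concludes the proof.
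\end{proof}

\subsection{Incoming and outgoing energies}
Let $u$ be a solution which, for $r\ge1$, satisfies
$$\mbox{(a)}\quad\Box u+|u|^{p-1}u=0,\ \ k=1,\ \ p\ge3,\qquad\mbox{or}\qquad\mbox{(b)}\quad|\Box u|\le Cr^{-3}.$$
Set $\psi=ru$, $L_\pm=\p_t\pm\p_r$, and
$$E_\pm=\int_{\mathbb S^2}|L_\pm\psi|^2d\omega,\qquad E_0=\int_{\mathbb S^2}\Big(\frac{|\nabla_\omega\psi|^2}{r^2}+\frac2{p+1}\frac{|\psi|^{p+1}}{r^{p-1}}\Big)d\omega .$$
The last term is omitted in case (b). Let $E=E_++E_-+E_0$, and assume that $\int_1^\infty E\,dr$ is bounded in time. By Hardy's inequality, this holds for the solutions in Theorems \ref{T1} and \ref{T2}.

\begin{lem}\label{L2}
Let $t_1<t_2$, $1\le\rho\le R/4$, $\ell=R+t_2-t$ and $\phi=\min\{1,4r^2/(r+\ell)^2\}$. In case {\rm(a)},
\begin{equation}\label{Mon}
\begin{split}
\int_R^\infty(E_++E_0)(t_2)\,dr&+c\int_{t_1}^{t_2}\!\!\int_{2\rho}^{\ell/2}\frac r{\ell^2}E_+\,drdt\\
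&\le\int_1^\infty\phi\,(E_++E_0)(t_1)\,dr+C\int_{t_1}^{t_2}\!\!\int_\rho^{2\rho}\frac\rho{\ell^2}E_0\,drdt .
\end{split}
\end{equation}
In case {\rm(b)}, the same holds with $CR^{-1/2}$ added on the right. Reversing time exchanges $E_+$ and $E_-$.
\end{lem}

\begin{proof}
In case (a), we have $L_-L_+\psi-r^{-2}\Delta_\omega\psi+r^{1-p}|\psi|^{p-1}\psi=0$. Multiply by $2L_+\psi$; this is justified by mollification, since $\Box u\in L^1_{loc}L^2$. As $p-1\ge2$, we get
$$L_-E_++L_+E_0+\frac2rE_0\le0 .$$
So for $\Phi=\chi(r/\rho)\phi$,
$$\frac d{dt}\int\Phi(E_++E_0)\,dr\le\int(L_-\Phi)E_+\,dr+\int\Big(L_+\Phi-\frac2r\Phi\Big)E_0\,dr .$$
For $r>\ell$ we have $\phi=1$. For $r<\ell$,
$$L_+\phi=\frac2r\phi,\qquad L_-\phi=-\frac{2(\ell-r)}{r(r+\ell)}\phi\le0 .$$
The derivative of the cut-off has a good sign in $L_-\Phi$, and contributes at most $C\rho\ell^{-2}$ to $L_+\Phi$. This proves \eqref{Mon}. In case (b), the additional term is bounded by
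\[C\iint\phi\,r^{-2}E_+^{1/2}drdt\le C\int_{t_1}^{t_2}\ell^{-3/2}dt\le CR^{-1/2}.\qedhere\]
\end{proof}

Put $\e_R=R^{-1}$ in case (a) and $\e_R=R^{-1/2}$ in case (b).

\begin{lem}\label{L3}
If $u$ is global, then for $4\le R<R'<\infty$,
$$\limsup_{t\to\infty}\int_R^\infty(E_++E_0)\,dr\le C\e_R,\qquad\limsup_{t\to\infty}\int_R^{R'}E\,dr\le C\e_R .$$
\end{lem}

\begin{proof}
Take $\rho=1$ in \eqref{Mon}, so that the last term is $O(R^{-1})$. Letting $t_2\to\infty$ with $t_1=0$, dominated convergence gives the first bound. Now put $A_R(t)=\int_R^\infty(E_-+E_0)\,dr$, and use the reversed inequality. Its weight at time $t_2$ is at most $1$, and tends to $0$ uniformly on $[1,R']$ as $t_2\to\infty$. Therefore
$$A_R(t_1)\le\liminf_{t\to\infty}A_{R'}(t)+C\e_R\quad\mbox{for all }t_1\ge0.$$
Thus $\limsup(A_R-A_{R'})\le C\e_R$, and the second bound follows.
\end{proof}

\subsection{Carleman estimates}
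Let $s=\ln r$ and $X=r\p_t$. In this subsection and in Section \ref{sec31}, $\|\cdot\|$ is the norm of $L^2(dt\,ds\,d\omega)$, and
$$\|z\|_1=\|z\|+\|\p_sz\|+\|\nabla_\omega z\|+\|Xz\| .$$
The field $X$ is skew-symmetric, $[\p_s,X]=X$, and
$$-r^{5/2}\Box Z=P(r^{1/2}Z),\qquad P=\p_s^2+\Delta_\omega-\tfrac14-X^2 .$$

Fix a smooth $\eta$ with $\eta=0$ on $(-\infty,1]$, $0\le\eta'\le1$, and $\eta'=1$ on $[2,\infty)$. With $\langle\sigma\rangle=(1+\sigma^2)^{1/2}$ and a small $\delta>0$, define for integers $n\ge0$
$$\varphi_n=\Big(n-\frac38\Big)s-\frac3{4\delta}\,\eta\big(\delta\ln\langle t/r\rangle\big).$$
On functions of $\sigma=t/r$ we have $\p_s=-\sigma\p_\sigma$ and $X=\p_\sigma$. The second term of $\varphi_n$ vanishes unless $\langle\sigma\rangle\ge e^{1/\delta}$. Consequently:
\begin{itemize}
\item $|\p_s\varphi_n-n|\le3/8$;
\item $X\varphi_n$, and the derivatives of $\varphi_n$ of orders two to four in $\p_s$ and $X$, are $O(\delta)$;
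\item for fixed $\delta$, $e^{2\varphi_n}$ is comparable to $r^{2n-3/4}\langle t/r\rangle^{-3/2}$, uniformly in $n$.
\end{itemize}
The first property keeps $\p_s\varphi_n$ away from the half-integers, and the third makes $e^{2\varphi_n}$ integrable in time. We also need truncated weights
$$\varphi_{n,j}=\varphi_0+n\,m_j(s),\qquad m_j(s)=\int_0^s\big(1-\chi(s'-j)\big)ds',\quad j\ge1.$$
They increase to $\varphi_n$ as $j\to\infty$, and $\varphi_{n,j}-\varphi_0$ is bounded on $s\ge0$.

\begin{lem}\label{L4}
There are $\delta>0$ and $C_0$ such that, for all $n,j\ge1$,
\begin{align}
\|e^\varphi y\|_1&\le C_0\|e^\varphi Py\|&&\mbox{if }\varphi=\varphi_n,\label{Car1}\\
\|e^\varphi y\|_1&\le C_0\|e^\varphi Py\|+C_n\|e^\varphi y\|&&\mbox{if }\varphi=\varphi_{n,j}.\label{Car2}
\end{align}
Here $y$ is any function supported in $s\ge0$ with $\|e^\varphi y\|_1+\|e^\varphi Py\|<\infty$, and $C_n$ depends only on $n$.
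\end{lem}

\begin{proof}
A cut-off of the form $\zeta(t/L,r/L)$ has derivatives in $\p_s,X$ which are bounded uniformly in $L$. Using such cut-offs and then mollifying, we reduce to smooth compactly supported $y$. Expanding in spherical harmonics, we replace $\frac14-\Delta_\omega$ by $\mu^2$, with $\mu\in\{\frac12,\frac32,\dots\}$. Write $\alpha=\p_s\varphi$ and $\beta=X\varphi=O(\delta)$.

\smallskip
\emph{Proof of \eqref{Car1}.} Let $z=e^\varphi y$. Then $e^\varphi Py=P_1z+P_2z+(2\beta X+(X\beta)-\beta^2)z$, where
$$P_1=\p_s^2+\alpha^2-\mu^2-X^2,\qquad P_2=-2\alpha\p_s-\alpha_s .$$
The operator $P_2$ is skew-symmetric, and $[X,P_2]=2\alpha X-2(X\alpha)\p_s-(X\alpha_s)$. Integration by parts gives
\begin{align*}
2\langle P_1z,P_2z\rangle&=\int\big(4\alpha_s|z_s|^2+(4\alpha^2\alpha_s-\alpha_{sss})|z|^2\big)+2\langle Xz,[X,P_2]z\rangle\\
&\ge4\int\alpha|Xz|^2-C\delta\big(\|z_s\|^2+\|Xz\|^2+n^2\|z\|^2\big).
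\end{align*}
Put $K^2=\|P_1z\|^2+n^2\|z_s\|^2+n\|Xz\|^2$. Since $\alpha\ge n/2$, we obtain
\begin{equation}\label{K1}
\|e^\varphi Py\|^2\ge cK^2-C\delta\big(K^2+n^2\|z\|^2\big),
\end{equation}
with $c,C$ independent of $\delta$. On the other hand,
$$\int(\mu^2-\alpha^2)|z|^2=-\langle P_1z,z\rangle-\|z_s\|^2+\|Xz\|^2 .$$
The function $\mu-\alpha$ has a constant sign, and $|\mu-\alpha|\ge1/8$. Considering the cases $\mu\le2n$ and $\mu>2n$, we see that $\Lambda=\inf|\mu^2-\alpha^2|\ge c(n+\mu)^2/n$. From $\Lambda\|z\|^2\le K\|z\|+K^2/n$ we deduce
\begin{equation}\label{K2}
(n+\mu)\|z\|\le CK .
\end{equation}
For small $\delta$, \eqref{K1} and \eqref{K2} imply \eqref{Car1}.

\smallskip
\emph{Proof of \eqref{Car2}.} Now $-3/8\le\alpha\le n+3/8$. For the two multipliers $y_s$ and $\lambda y$, with $\lambda=\alpha+7/8$, we find
\begin{align*}
-\int e^{2\varphi}y_s\,Py&=\int e^{2\varphi}\big(\alpha|y_s|^2-\alpha\mu^2|y|^2+(\alpha+1)|Xy|^2-2\beta y_sXy\big),\\
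-\int e^{2\varphi}\lambda y\,Py&=\int e^{2\varphi}\lambda\big(|y_s|^2+\mu^2|y|^2-|Xy|^2\big)+O_n\big(\|e^\varphi y\|^2\big).
\end{align*}
In the sum, the coefficients of $|y_s|^2$, $\mu^2|y|^2$ and $|Xy|^2$ are $2\alpha+\frac78\ge\frac18$, $\frac78$ and $\frac18$. If $|\beta|\le1/16$, the cross term is absorbed, and the Cauchy--Schwarz inequality yields \eqref{Car2}.
\end{proof}

\section{Proof of the Liouville theorem}\label{sec3}

For $h>0$, let $Z_h(t)=v(t+h)-v(t)$. It satisfies the homogeneous boundary conditions, and
\begin{equation}\label{Zh}
|\Box Z_h|\le\big(V(t)+V(t+h)\big)|Z_h| .
\end{equation}

\subsection{The solution is stationary far away}\label{sec31}
By \eqref{H2}, the norm of $r^2V(t)$ in $L^3([s_0,s_0+1]\times\mathbb S^2)$ tends to $0$ as $s_0\to\infty$, uniformly in $t$. We apply the embedding $H^1\subset L^6$ on these cylinders and sum. This gives a radius $R\ge1$, fixed from now on, such that for all $h$ and all $z$ supported in $r\ge R$,
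$$\big\|r^2\big(V(t)+V(t+h)\big)z\big\|\le\frac1{2C_0}\|z\|_1 .$$
Let $y_h=r^{1/2}\chi(r/R)Z_h$. The norm of $Z_h(t)$ in $H^1(R<r<2R)$ is bounded uniformly in $t$ and $h$, and $\langle t/r\rangle^{-3/2}$ is integrable in $t$. So \eqref{Zh} gives, for $\varphi=\varphi_n$ or $\varphi_{n,j}$,
\begin{equation}\label{Abs}
\|e^\varphi Py_h\|\le\frac1{2C_0}\|e^\varphi y_h\|_1+C_R(2R)^n,
\end{equation}
where $C_R$ does not depend on $h$, $n$ or $j$.

Define
$$I_n=\iint_{r>R}e^{2\varphi_n}|\p_tv|^2dxdt .$$
We have $\int e^{2\varphi_0}dt\le Cr^{1/4}$ and $ds\,d\omega=r^{-3}dx$. Summing \eqref{H1} over dyadic shells, and using $Z_h=\int_0^h\p_tv(\cdot+\tau)d\tau$, we get
\begin{equation}\label{Base}
I_0<\infty,\qquad\|e^{\varphi_0}y_h\|_1<\infty\quad\mbox{for each }h.
\end{equation}

Suppose that $I_{n-1}<\infty$ for some $n\ge1$. On $r\ge R$, a time translation of size at most $h$ changes $e^{\varphi_{n-1}}$ by a bounded factor. Hence
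$$\|e^{\varphi_n}y_h\|^2\le\iint_{r>R}e^{2\varphi_{n-1}}|Z_h|^2dxdt\le C_hI_{n-1}<\infty .$$
By \eqref{Base} and \eqref{Abs}, estimate \eqref{Car2} applies to $y_h$, and shows that $\|e^{\varphi_{n,j}}y_h\|_1$ is bounded in $j$. Thus $\|e^{\varphi_n}y_h\|_1<\infty$. We may now use \eqref{Car1} and \eqref{Abs}, which give $\|e^{\varphi_n}y_h\|_1\le C_R(2R)^n$. In particular,
\begin{equation}\label{Unif}
\iint_{r>2R}e^{2\varphi_n}|\p_tv(t+h)-\p_tv(t)|^2dxdt\le C_R(2R)^{2n}\quad\mbox{for \emph{every} }h>0.
\end{equation}
Since $v$ is bounded,
$$\frac1T\int_0^T\big(\p_tv(t+h)-\p_tv(t)\big)dh=\frac{v(t+T)-v(t)}T-\p_tv(t)\longrightarrow-\p_tv(t)\quad\mbox{as }T\to\infty .$$
We average \eqref{Unif}, apply Fatou's lemma, and add the contribution of $R<r<2R$. The result is
$$I_n\le C_R(2R)^{2n}.$$
By induction this holds for all $n\ge1$, with a constant independent of $n$. Letting $n\to\infty$, we conclude that
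\begin{equation}\label{Far}
\p_tv=0\quad\mbox{for }\;r>2R .
\end{equation}

\subsection{Convex obstacles}
We use H\"ormander's uniqueness theorem \cite[\S28.3]{H} in the following form. Let $Z\in H^1_{loc}$ satisfy $|\Box Z|\le C|Z|$ near a point where $\Phi=\Phi_0$ and $|\p_t\Phi|<|\nabla\Phi|$. Suppose that the Hessian of $\Phi$ is positive on the nonzero null vectors, and that $Z=0$ where $\Phi>\Phi_0$. Then $Z=0$ near this point. Being a consequence of a scalar Carleman estimate, this also holds for vector valued $Z$.

Let $\overline B(x_0,\rho)$ be a closed ball containing $\O$. Suppose that the support of $Z_h$ contains a point $(t_0,x)$ with $|x-x_0|>\rho$. By \eqref{Far}, the function $\Phi=|x-x_0|^2-\e(t-t_0)^2$ attains its maximum over this support. At a maximum point we have $|x-x_0|>\rho$ and $|\p_t\Phi|\le C\sqrt\e$. For small $\e>0$, the uniqueness theorem and \eqref{Zh} give a contradiction. A compact convex set is the intersection of the closed balls containing it. Hence $Z_h=0$ for all $h$.

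\subsection{Nontrapping obstacles}
Let $f$ be a polynomial in $y$ of degree at most $d$, and put $D'=D_{2R+1}$. Suppose that $\vec z$ is bounded in $\H$ on $\R$ and supported in $r\le2R$. Duhamel's formula on a long fixed interval and Lemma \ref{L1} give
\begin{equation}\label{Obs}
\sup_t\|\vec z(t)\|_\H\le C\sup_t\|\Box z(t)\|_{L^2}.
\end{equation}
By \eqref{Far}, this applies to every time derivative of positive order of a time mollification of $v$. Let $\mathcal X$ be the space with norm
$$\|z\|_{\mathcal X}=\sum_{i=0}^2\sup_{t\in\R}\|\p_t^iz(t)\|_{H^{2-i}(D')}.$$
It is an algebra, because $H^2\subset L^\infty$ and $H^1\subset L^4$. As $v$ is bounded, $\p_t[f(x,v)]$ is bounded in $L^2$. So \eqref{Obs} for $\p_tv$ and elliptic regularity show that $v\in\mathcal X$.

Next, we apply \eqref{Obs} to $\p_t^{j+1}v$ and $\p_t^{j+2}v$, and elliptic regularity to
$$\Delta\p_t^{j+1}v=\p_t^{j+3}v+\p_t^{j+1}[f(x,v)].$$
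Removing the mollification, we obtain successively
$$\|\p_t^{j+1}v\|_{\mathcal X}\le C\|\p_t^j[f(x,v)]\|_{\mathcal X},\qquad j\ge0 .$$
By Leibniz's rule and induction, $\|\p_t^jv\|_{\mathcal X}\le Y^{(j)}(0)$, where $Y'=C(1+Y)^d$, $Y(0)=\|v\|_{\mathcal X}$ and $C$ is large. The function $Y$ is analytic near $0$. Therefore $v$ extends holomorphically to a strip $|{\rm Im}\,t|<\sigma$, with values in $H^2(D')$.

Fix $t_0\in\R$, and let $w(\tau,x)=\p_tv(t_0+i\tau,x)$. This function solves the \emph{elliptic} system
$$\p_\tau^2w+\Delta w=\p_yf\big(x,v(t_0+i\tau,x)\big)w\quad\mbox{in }\;(-\sigma,\sigma)\times D',$$
whose coefficients are locally bounded. It vanishes for $r>2R$, and $D'$ is connected. Aronszajn's unique continuation theorem \cite{Ar} gives $w=0$. Theorem \ref{T3} is proved.\qed

\section{Proof of the convergence theorems}\label{sec4}

Let $u$ be as in Theorem \ref{T1} or \ref{T2}. Take $t_n\to\infty$ and put $u_n=u(t_n+\cdot)$. Along a subsequence, $u_n\to v$ in $C(J,L^2(D_R))$ for every compact interval $J$ and every $R$, and $\p u_n(t)\rightharpoonup\p v(t)$ in $L^2$ for every $t\in\R$. By Lemma \ref{L3} and lower semicontinuity, the energies of $v$ satisfy
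\begin{equation}\label{Tail}
\sup_{t\in\R}\int_R^\infty E\,dr\le C\e_R\quad\mbox{for }R\ge4.
\end{equation}
We will show that $v$ is stationary and that the convergence is locally strong.

\subsection{Strong convergence and proof of Theorem \ref{T2}}

\begin{lem}\label{L5}
Assume that $f(x,v)\in L^1_{loc}(\R,L^2(D))$, and that $f(x,u_n)\to f(x,v)$ in $L^1L^2(J\times D_R)$ for all $J$ and $R$. Then $v$ is an entire solution, and $\p u_n(0)\to\p v(0)$ in $L^2(D_\rho)$ for every $\rho$.
\end{lem}

\begin{proof}
The first assertion follows by passing to the limit in Duhamel's formula, using finite speed of propagation. Let $z_n=u_n-v$. Fix $R\ge4$, $\rho\ge1$, $T>0$, and set $R'=2R+\rho+T$. With the cut-offs $\chi(r/R)$ and $\chi(r/R')$, split $\vec z_n(-T)$ into three pieces, supported in $r\le2R$, in $R\le r\le2R'$ and in $r\ge R'$.

The first piece is handled by Lemma \ref{L1}. The norm of the second has upper limit at most $C\e_R^{1/2}$, by Lemma \ref{L3}, \eqref{Tail} and the convergence $z_n\to0$ in $L^2_{loc}$. The third does not reach $D_\rho$ by time $0$. The source contributes $o(1)$. Hence
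$$\limsup_{n\to\infty}\|\p z_n(0)\|_{L^2(D_\rho)}\le Ce^{-c(T-2R-\rho)}+C\e_R^{1/2}.$$
Let $T\to\infty$, then $R\to\infty$.
\end{proof}

In Theorem \ref{T2} we are in case (b), and $|v|\le M/(1+r)$. The assumptions of Lemma \ref{L5} clearly hold. Condition \eqref{H1} follows from \eqref{Tail} and $|rv|\le M$, and \eqref{H2} follows from $V=o(r^{-2})$. By Theorem \ref{T3}, $v\in\mathcal S$. Since the sequence $t_n$ was arbitrary, Theorem \ref{T2} is proved.\qed

\subsection{The limit solution in the defocusing case}
From now on $f$ is given by \eqref{Def}, so we are in case (a). By \eqref{Tail}, the norm of $rv$ in $L^2(\mathbb S^2)$ changes by $O(1)$ across each dyadic shell, and is therefore $O(\ln r)$. Together with Sobolev's inequality, this gives for $R\ge4$ and all $t$
\begin{equation}\label{Tail2}
\|\p v(t)\|_{L^2(r>R)}+\|r^{-1}v(t)\|_{L^2(r>R)}+\|v(t)\|_{L^6(r>R)}\le C\omega_R,\qquad\omega_R=\frac{\ln R}{\sqrt R}.
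\end{equation}
In particular \eqref{H1} holds.

We treat first the cases (i), (ii) and (iv). In these cases
$$\theta_K:=K^{p-5}\sup_{t\ge0}\|u(t)1_{|u|>K}\|_{L^6}\longrightarrow0\quad\mbox{as }K\to\infty .$$
For $K\ge1$ and $|J|\le1$, H\"older's inequality gives
$$\||u|^p1_{|u|\le K}\|_{L^1L^2(J\times D)}\le CK^2|J|,\qquad\||u|^p1_{|u|>K}\|_{L^1L^2(J\times D)}\le\theta_K\|u\|_{L^4L^{12}(J\times D)}^4.$$
We choose $K$ large and then $|J|$ small. By \eqref{Str} and a continuity argument,
\begin{equation}\label{Loc}
\|u\|_{L^4L^{12}(J\times D)}+\|u\|_{L^{7/2}L^{14}(J\times D)}\le C\quad\mbox{whenever }|J|\le1 .
\end{equation}
By Fatou's lemma, $v$ satisfies the same bounds. Truncating the nonlinearity at height $K$ thus produces an error $O(\theta_K)$ in $L^1L^2$ on unit intervals, both for $u_n$ and for $v$. So Lemma \ref{L5} applies.

\begin{lem}\label{L6}
The function $v$ is bounded, and $|v(t,x)|\le C(1+r)^{-1/5}$.
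\end{lem}

\begin{proof}
\emph{Step 1.} Let $\Sigma=\{|t-t_0|\le R/4,\ r\ge R/2+|t-t_0|\}$ and $Y=\|v\|_{L^4L^{12}(\Sigma)}$. We use the Strichartz estimate in $\R^3$, finite speed of propagation, \eqref{Tail2} and $|v|^p\le|v|^3+|v|^5$. They give
$$Y\le C(\omega_R+R\omega_R^3+\omega_RY^4).$$
The same holds on shorter time intervals. For large $R$, a continuity argument yields
\begin{equation}\label{Box}
\|v\|_{L^4L^{12}(J\times\{r>R\})}\le CR^{-2/5}\quad\mbox{whenever }|J|\le20R .
\end{equation}

\emph{Step 2.} For $0<h\le1$, put $Z=v(\cdot+h)-v$, $F=\Box Z$ and $M_h=\sup_t\|\vec Z(t)\|_\H$. Then
$$\|Z(t)\|_{L^6}\le CM_h,\qquad\|Z(t)\|_{L^2}\le Ch,\qquad|F|\le C\big(|v|^{p-1}+|v(\cdot+h)|^{p-1}+1_{B_1}\big)|Z|.$$
We have $|v|^{p-1}\le K^4+K^{p-5}v^41_{|v|>K}$. Interpolating between $L^\infty L^6$ and $L^{7/2}L^{14}$, the last term is $O(\theta_K^{1/2})$ in $L^1L^3$ on unit intervals. Hence
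\begin{equation}\label{F1}
\|F\|_{L^1L^2(J\times D)}\le C\theta_K^{1/2}M_h+CK^4h\quad\mbox{if }|J|\le1 .
\end{equation}
We also have $|v|^{p-1}\le R^{-3/2}+2R^{3/2}v^4$. By \eqref{Box}, for large $R$,
\begin{equation}\label{F2}
\|F\|_{L^1L^2(|t|\le8R,\;R<r<2R)}\le CR^{-1/10}(M_h+h).
\end{equation}

\emph{Step 3.} By \eqref{Tail2} and Lemma \ref{L1}, $S(-t)\vec Z(t)\rightharpoonup0$ as $t\to\pm\infty$. So, with weakly convergent integrals,
$$\vec Z(0)=\int_{-\infty}^0S(-t)(0,F(t))\,dt=-\int_0^\infty S(-t)(0,F(t))\,dt .$$
Let $a_-$ and $a_+$ be the contributions of $F1_{r\ge|t|/4}$ to these two expressions. They converge absolutely by \eqref{F1} and \eqref{F2}. The remaining parts are supported in $r<|t|/4$, so Lemma \ref{L1} gives
$$\big|\langle\vec Z(0)-a_-,\vec Z(0)-a_+\rangle_\H\big|\le C\Big(\int_\R e^{-c|t|}\|F(t)\|_{L^2}dt\Big)^2 .$$
It follows that
$$\|\vec Z(0)\|_\H\le C\|F\|_{L^1L^2(r\ge|t|/4)}+C\int_\R e^{-c|t|}\|F(t)\|_{L^2}dt .$$
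In the first term, use \eqref{F1} for $|t|\le4R_0$ and \eqref{F2} for dyadic $R\ge R_0$. In the second, use \eqref{F1}. All the bounds are invariant under time translation, hence
$$M_h\le C\big(R_0\theta_K^{1/2}+R_0^{-1/10}\big)M_h+CR_0K^4h .$$
Choosing $R_0$ and then $K$ large, we get $M_h\le Ch$. Thus $\p_{tt}v\in L^\infty L^2$.

\smallskip
\emph{Step 4.} For almost every $t$, the function $H=-\Delta v+|v|^{p-1}v=-\p_{tt}v-Wv$ is bounded in $L^2(D)$. The nonlinear term has the good sign and the boundary data are smooth. De Giorgi's local estimate therefore bounds $v$ up to the boundary. For $|x|>8$ and $\rho\le1$ it reads
$$|v(t,x)|\le C\big(\rho^{-1/2}\|v(t)\|_{L^6(B(x,\rho))}+\rho^{1/2}\|H(t)\|_{L^2}\big).$$
Take $\rho=\omega_{|x|}$ and use \eqref{Tail2}.
\end{proof}

It remains to check \eqref{H2}, where $V=p|v|^{p-1}$ for $r\ge1$. If $p>3$, Lemma \ref{L6} and \eqref{Tail2} give
$$R\|V(t)\|_{L^3(r>R)}\le CR\,\|v\|_{L^\infty(r>R)}^{p-3}\|v(t)\|_{L^6(r>R)}^2\le CR^{-(p-3)/5}(\ln R)^2\longrightarrow0 .$$
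For $p=3$ the bound \eqref{Tail} is scale invariant, and we have to improve it.

\begin{lem}\label{L7}
If $p=3$, then $R\sup_t\|v(t)\|_{L^6(R<r<2R)}^2\to0$ as $R\to\infty$.
\end{lem}

\begin{proof}
Apply Lemma \ref{L2} to $v$, and let $t_1\to-\infty$. The first term on the right of \eqref{Mon} tends to $0$ by \eqref{Tail}. Taking $\rho=1$ and using both time directions, we find
$$\int_J\int_2^{R/2}r(E_++E_-)\,drdt\le CR\quad\mbox{whenever }|J|=R .$$
Let $\kappa(t)=R/(R+|t|)^2$. Summing over such intervals, $\int_\R\kappa\int_2^{R/2}r(E_++E_-)\,drdt\le C$. For large $R$, there is thus a dyadic $\rho\in[8,R/8]$ such that
$$d:=\int_\R\kappa\int_{\rho/2}^{4\rho}r(E_++E_-)\,drdt\le\frac C{\ln R}.$$
Choose a smooth $\zeta(r)\ge0$, supported in $[\rho/2,4\rho]$, equal to $1$ on $[\rho,2\rho]$, with $|\zeta'|\le C/\rho$. Multiplying the equation for $\psi=rv$ by $\kappa\zeta\psi$, we get
$$\iint\kappa\zeta E_0\,drdt\le\iiint\big(\kappa\zeta(\psi_t^2-\psi_r^2)+\kappa'\zeta\psi\psi_t-\kappa\zeta'\psi\psi_r\big)\,d\omega drdt .$$
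By \eqref{Tail}, the integral of $\psi^4$ over $[\rho/2,4\rho]\times\mathbb S^2$ is $O(\rho)$, and hence so is that of $\psi^2$. Since $|\kappa'|\le2\kappa/R$, it follows that
$$\rho\int_\R\kappa\int_\rho^{2\rho}E_0\,drdt\le C(d+\sqrt d).$$
Now use \eqref{Mon} again, in both directions, with this $\rho$ and $t_2=0$. Here $\ell^{-2}=\kappa/R$, so
$$N_R:=R\int_R^\infty E(0)\,dr\le C(\ln R)^{-1/2}.$$
Sobolev's and H\"older's inequalities on the shell $R<r<2R$ give
$$R\|v(0)\|_{L^6}^2\le CR\big(\|\nabla v(0)\|_{L^2}^2+R^{-2}\|v(0)\|_{L^2}^2\big)\le C\big(N_R+\sqrt{N_R}\big).$$
The same argument applies at every time, with the same constants.
\end{proof}

\subsection{Proof of Theorem \ref{T1} in cases (i), (ii) and (iv)}
Hypothesis \eqref{Geo} holds, since $f$ is a polynomial for $p=3$ and $p=5$. We have verified the other assumptions of Theorem \ref{T3}, so $v\in\mathcal S$. By Lemma \ref{L5} and Sobolev's inequality, $u(t_n)\to v$ locally in energy and in $L^{p+1}$. By Lemma \ref{L3},
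\begin{equation}\label{Pot}
\limsup_{t\to\infty}\int_{r>R}|u(t)|^{p+1}dx\le\frac CR .
\end{equation}
So the convergence holds in $L^{p+1}(D)$. As $t_n$ was arbitrary, \eqref{Conv} follows, and $\mathcal S\neq\emptyset$. If $W\ge0$, the function $f(x,\cdot)$ is strictly increasing. Testing the equation for the difference of two elements of $\mathcal S$ against this difference shows that they coincide.\qed

\subsection{Proof of Theorem \ref{T1} in case (iii)}
It suffices to prove \eqref{NC}. By Bahouri and G\'erard \cite{BG}, the $L^5L^{10}$ norm of a solution of $\Box u+u^5=0$ in $\R^3$ is bounded by a function of its energy. The term $Wu$ is uniformly small in $L^1L^2$ on short intervals. By the standard perturbation argument, see also \cite{JLX}, $u$ is bounded in $L^5L^{10}$ on unit intervals. Hence $v$ is an entire solution.

Let $e[u]=\frac12|\p u|^2+\frac16u^6$ and $\zeta_R=1-\chi(r/R)$, for dyadic $R\ge4$. Both $u$ and $v$ satisfy the local energy and virial identities
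\begin{align*}
\frac d{dt}\int\zeta_R\Big(e[u]+\frac12Wu^2\Big)dx&=O(R^{-1}),\\
\frac d{dt}\int\zeta_R\,\p_tu\,(x\cdot\nabla u+u)\,dx&=-\int\zeta_R\Big(e[u]+\frac13u^6\Big)dx+\frac12\int(W+x\cdot\nabla W)u^2dx\\
&\quad+O\Big(\int_{R<r<2R}\big(e[u]+r^{-2}u^2\big)dx\Big).
\end{align*}
By the first identity, along a further subsequence, the limits
$$d_R(t)=\lim_{n\to\infty}\int\zeta_R\big(e[u_n]-e[v]\big)(t)\,dx$$
exist for all $t$ and are $CR^{-1}$-Lipschitz. Lower semicontinuity, Lemma \ref{L3} and \eqref{Tail2} give $0\le d_R\le d_{R'}\le d_R+C\omega_R^2$ for $R'>R$. Therefore $d_\infty=\lim_Rd_R(t)$ does not depend on $t$.

Now subtract the virial identities for $u_n$ and $v$, integrate over $[0,T]$, and let $n\to\infty$. The terms containing $W$ cancel in the limit, and the $u^6$ term is lower semicontinuous. The differentiated quantity is $O(R)$. We obtain
$$T\big(d_\infty-C\omega_R^2\big)\le\int_0^Td_R\,dt\le CR+CT\omega_R^2 .$$
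Letting $T\to\infty$ and then $R\to\infty$ gives $d_\infty=0$. Thus $u(t_n)\to v(0)$ in $L^6_{loc}$, and in $L^6$ by \eqref{Pot}. The set $\{u(t):t\ge0\}$ is therefore relatively compact in $L^6$, which implies \eqref{NC}.\qed

\subsection{Proof of Corollary \ref{C1}}
By Theorem \ref{T1}, $\|u(t)\|_{L^6}\to0$. Outside a nontrapping obstacle, the $L^4L^{12}$ bound in \eqref{Str} holds on arbitrary intervals, for both boundary conditions \cite{BSS,HMSSZ}. Hence $Y=\|u\|_{L^4L^{12}([T,T']\times D)}$ satisfies
$$Y\le C+C\sup_{t\ge T}\|u(t)\|_{L^6}\,Y^4 .$$
For large $T$, a continuity argument bounds $Y$ uniformly in $T'$. So $u^5\in L^1L^2((0,\infty)\times D)$, and $u$ scatters. If the trajectory is relatively compact, then \eqref{NC} holds, and \eqref{Conv} forces $\vec u(t)\to0$ in $\H$. Conservation of energy gives $u=0$.\qed

\section{Further remarks}\label{sec5}

The main remaining question is whether \eqref{NC} always holds outside a nontrapping obstacle. A concentrating wave changes its directions of propagation at a focus, and the boundary may then focus it again. The nontrapping condition concerns linear rays only, so it does not obviously exclude an infinite repetition of this process.

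\medskip
We assumed that $f$ is a polynomial only in order to continue $\p_tv=0$ into the convex hull of $\O$. For $3<p<5$ and any nontrapping obstacle, the proof still shows that all limit solutions are stationary outside this hull. We do not know whether they are stationary inside.

\medskip
If $\mathcal S$ is finite, then \eqref{Conv} and the continuity of $u$ imply convergence to a single stationary solution. It would be interesting to know whether this is true in general, and to find the rate of convergence. Finally, one would like to weaken the pointwise assumption in Theorem \ref{T2}, so as to describe all the global solutions of \eqref{Sys} above the critical curve of \cite{JSY}.

\end{document}
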